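\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Fl}{\operatorname{Fl}}

\title[Integral Chow groups in small degree]
{Integral Chow groups of projective schemes of small degree\\
\vspace{0.5cm}
Groupes de Chow entiers des sch\'emas projectifs de petit degr\'e}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^N$ be defined over an algebraically closed field by equations of degrees $d_1,\dots,d_r$. For $m\geq 2$ and $\sum d_l^{m+1}\leq N$, we prove that the integral Chow group $\CH_m(X)$ is freely generated by the class of a linear space, whatever the characteristic and the singularities. We also treat schemes of linear subspaces, higher Chow groups and some non-closed fields. The exponent $m+1$ cannot be replaced by a number smaller than $m$.

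\vskip 0.5\baselineskip
\noindent R\'ESUM\'E.
Soit $X\subset\PP^N$ d\'efini sur un corps alg\'ebriquement clos par des \'equations de degr\'es $d_1,\dots,d_r$. Pour $m\geq2$ et $\sum d_l^{m+1}\leq N$, on montre que le groupe de Chow entier $\CH_m(X)$ est librement engendr\'e par la classe d'un espace lin\'eaire, sans hypoth\`ese sur la caract\'eristique ni sur les singularit\'es. On traite aussi les sch\'emas de sous-espaces lin\'eaires, les groupes de Chow sup\'erieurs et certains corps non clos. L'exposant $m+1$ ne peut \^etre remplac\'e par un nombre strictement inf\'erieur \`a $m$.
\end{abstract}

\maketitle

\section{Introduction}

Roitman proved that a complete intersection $X\subset \PP^N$ of degrees $d_1\geq\dots\geq d_r$, with $\sum d_l\leq N$, satisfies $\CH_0(X)=\ZZ$ \cite{Roi}. The conjectures of Bloch and Beilinson lead one to expect that $\CH_m(X)\otimes\QQ=\QQ$ for $m<\lfloor (N-d_2-\dots-d_r)/d_1\rfloor$. Paranjape obtained this equality for $N$ very large \cite{Par}. Esnault, Levine and Viehweg obtained it for arbitrary equations when $\sum\binom{d_l+m}{m+1}\leq N$, with a correction for quadrics \cite{ELV}; see \cite{Ot}, \cite{HI} for refinements, and \cite{DM} for one-cycles on varieties of linear subspaces.

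These results concern rational coefficients, and leave open whether the groups have torsion. For $m\geq1$, and apart from quadrics, the integral results that we know concern smooth varieties and $m\leq 2$. Tian and Zong proved that $\CH_1$ of a smooth complex complete intersection with $\sum d_l<N$ is generated by lines \cite{TZ}. Pan proved that $\CH_2(X)=\ZZ$ for a smooth complex hypersurface with $d^3\leq N$ whose variety of lines is smooth \cite{Pan}, and Mboro studied $\CH_2$ of cubics \cite{Mb}. Pan's inequality is the $3$-Fano condition. More generally, for a smooth complete intersection, $\sum d_l^{m+1}\leq N$ expresses the positivity of the first $m+1$ Chern characters. This raises the question whether that inequality forces $\CH_m(X)=\ZZ$ for every $m$.

In this note we answer the question affirmatively for all $m\geq 2$, in every characteristic. The scheme $X$ may be singular, reducible, or of dimension larger than expected. In the same range we prove that the scheme of $j$-planes of $X$ has the same Chow groups as the Grassmannian in dimension at most $m-j$. In a slightly smaller range we obtain the analogous comparison of $X$ with $\PP^N$ for Chow groups with coefficients in any cycle module, and hence for higher Chow groups. All this holds over finite fields and function fields after shifting the exponent (Theorem \ref{th}). Our exponent $m+1$ is that of \cite{ELV}; we do not enlarge the range known with rational coefficients. In contrast with what is expected rationally, no linear bound is possible for $m\geq2$: singular hypersurfaces show that the exponent must be at least $m$ (Proposition \ref{ex}). We do not know the best exponent between $m$ and $m+1$.

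As in \cite{Par} and \cite{ELV}, we replace a cycle by cycles swept out by larger and larger linear spaces. To keep control of torsion, we construct these spaces over the function field of the parameter variety, without any finite extension. For this we extend to linear spaces the known construction of a pair of lines joining two points of a variety of small degree (compare \cite{dJS}, \cite{Pi}). Each time the linear spaces gain a dimension, the parameter variety loses one, so that the exponent is the same at every step.

\section{Integral Chow groups of projective schemes of small degree}

The \emph{$\tau$-weight} of a system of forms of positive degrees is the sum of the $\tau$-th powers of these degrees. We say that a field has \emph{level} $\leq\tau$ if every system of forms over it, in more variables than its $\tau$-weight, has a nontrivial zero. Level $\leq0$ means algebraically closed, and finite fields have level $\leq 1$ by Chevalley's theorem. If $K$ has level $\leq i$, a finitely generated extension of transcendence degree $t$ has level $\leq i+t$. This is the argument of Tsen and Lang: one expands the unknowns in a basis of a finite extension, or as polynomials of large degree in a transcendental element (see \cite[Chapter 5]{Pf}).

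Throughout, $K$ is a field of level $\leq i$, and $X\subset\PP^N_K$ is defined by forms $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r\geq1$, with at least one $d_l\geq 2$. The forms may be zero. For an extension $L/K$, a subspace $E\subset L^{N+1}$ is called \emph{isotropic} if $\PP(E)\subset X_L$. Two isotropic subspaces of dimension $s+1$ are \emph{adjacent} if their sum is isotropic of dimension $s+2$. For $s,\tau\geq0$ we set
$$b_{s,\tau}(d):=d^\tau+2\sum_{a=1}^{d-1}a^\tau\binom{d-a+s}{s}.$$

\begin{lem}\label{num}
The number $b_{s,\tau}(d)$ is nondecreasing in $s$ and $\tau$. Moreover:
\begin{enumerate}
\item if $\tau\geq1$ or $s\geq2$, then $b_{s,\tau}(d)\leq d^{s+\tau+1}$;
\item if $\tau\geq1$ and $d\geq2$, then $b_{0,\tau}(d)\leq d^{\tau+1}-(\tau-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Raising $s$ or $\tau$ by one multiplies each term by a factor between $1$ and $d$. This gives the monotonicity, and reduces (1) to
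$$b_{0,1}(d)=d^2,\qquad b_{2,0}(d)=\tfrac13d(d+1)(d+2)-1\leq d^3.$$
For (2), we have $d^{\tau+1}-b_{0,\tau}(d)=2\sum_{a=1}^{d-1}a(d^{\tau-1}-a^{\tau-1})\geq 2^\tau-2\geq\tau-1$.
\end{proof}

\begin{lem}\label{chain}
Let $L/K$ be an extension of level $\leq\tau$.
\begin{enumerate}
\item If $s\geq-1$ and $\sum d_l^{s+\tau+1}<N-s$, every isotropic subspace of dimension $s+1$ lies in one of dimension $s+2$.
\item If $s\geq0$ and $\sum b_{s,\tau}(d_l)\leq N$, every isotropic subspace of dimension at most $s+1$ lies in one of dimension $s+1$. Any two isotropic subspaces of dimension $s+1$ are joined by a chain of adjacent ones, all defined over $L$.
\end{enumerate}
\end{lem}

\begin{proof}
The case $s=-1$ of (1) is the definition of the level. Let $s\geq0$, let $e_0,\dots,e_s$ be a basis of an isotropic subspace $E$, and let $f$ be one of our forms, of degree $d$. Write
\begin{equation}\label{exp}
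f(\lambda_0e_0+\dots+\lambda_se_s+z)=\sum_{a=1}^d\ \sum_{|I|=d-a}\lambda^I f_I(z).
\end{equation}
The subspace $E+Lz$ is isotropic if and only if all the $f_I(z)$ vanish, for all $f$. There are $\binom{d-a+s}{s}\leq d^s$ forms $f_I$ of degree $a$. So the whole system has $\tau$-weight at most $\sum d_l^{s+\tau+1}$, and solving it in a complement of $E$ proves (1).

For (2), let $E,E'$ be isotropic of dimension $s+1$, and let $D=E\cap E'$ have dimension $u$. We claim that there is a vector $z\notin D$ such that $E+Lz$ and $E'+Lz$ are isotropic. Choose bases of $E$ and $E'$ extending the same basis of $D$. The two systems (\ref{exp}) have in common the form $f(z)$ and, if $d\geq2$, the $u$ forms of degree $d-1$ attached to the basis of $D$. Their union therefore has $\tau$-weight at most
$$\sum b_{s,\tau}(d_l)-u<N+1-u.$$
It has a nontrivial zero in a complement of $D$, which proves the claim.

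There is an isotropic vector, since $\sum d_l^\tau\leq N$. The claim with $E=E'$, applied to the smaller values of $s$, then gives the first assertion. If $E\neq E'$, choose subspaces $E_1\subset E+Lz$ and $E_1'\subset E'+Lz$ of dimension $s+1$ containing $D+Lz$. They are equal or adjacent to $E$ and $E'$ respectively, and $\dim (E_1\cap E_1')>u$. The second assertion follows by descending induction on $u$.
\end{proof}

Fix $j\geq0$. For a vector space or a vector bundle $E$, let $G(E)$ be the Grassmannian of its $(j+1)$-dimensional subspaces. Let $F_j(X)\subset G(K^{N+1})$ be the scheme of $j$-planes contained in $X$, so that $F_0(X)=X$. Over any field, the Schubert varieties of a flag form a basis of the Chow groups of a Grassmannian \cite[Chapter 14]{F}. Those of dimension $c$ consist of subspaces lying in the member of dimension $j+1+c$ of the flag. Hence, for vector spaces $E\subset E'$,
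\begin{equation}\label{sch}
\CH_c(G(E))\xrightarrow{\ \sim\ }\CH_c(G(E'))\qquad\text{if }\dim E\geq j+1+c.
\end{equation}

\begin{prop}\label{fano}
Let $q\geq0$ and $m=j+q$. Suppose that
$$\sum_l b_{s,\,i+m-s}(d_l)\leq N\qquad\text{for }s=0,\dots,m.$$
Then there is an isotropic subspace $\Pi\subset K^{N+1}$ of dimension $m+1$, and for any such $\Pi$ both maps
$$\CH_q(G(\Pi))\longrightarrow \CH_q(F_j(X))\longrightarrow\CH_q(G(K^{N+1}))$$
are isomorphisms.
\end{prop}

\begin{proof}
The subspace $\Pi$ exists by Lemma \ref{chain} (2), and the composite map is bijective by (\ref{sch}). Let $P$ be the image of the first map. We prove the following statement by induction on $t\leq q$.

\smallskip
$(\ast_t)$ \emph{Let $W$ be an integral projective $K$-scheme of dimension $t$. Let $\mathcal E\subset\mathcal O_W^{N+1}$ be a subbundle of rank at most $m-t+1$ with isotropic fibres. Then the proper morphism $G(\mathcal E)\to F_j(X)$ sends $\CH_q(G(\mathcal E))$ into $P$.}
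\smallskip

\noindent This suffices: applied to a $q$-dimensional subvariety $W\subset F_j(X)$ with its tautological bundle, $(\ast_q)$ gives $[W]\in P$.

Put $L=K(W)$ and $s=m-t$. The field $L$ has level $\leq i+m-s$. By Lemma \ref{chain} (2), there is a chain $E_0,\dots,E_k$ of adjacent isotropic subspaces of $L^{N+1}$, of dimension $s+1$, with $\mathcal E_L\subset E_0$ and $E_k\subset\Pi_L$. Consider the finite collection formed by $\mathcal E_L$, the $E_h$ and the sums $E_{h-1}+E_h$. Taking the closure of a graph in a product of Grassmannians, we find a projective birational morphism $W'\to W$, with $W'$ integral, on which each member $S$ of the collection extends to a subbundle $\mathcal S$. These subbundles have isotropic fibres, and the inclusions between them persist.

The restriction to the generic fibre
$$\CH_q(G(\mathcal S))\longrightarrow\CH_{q-t}(G(S))$$
is surjective. By localization, its kernel is generated by cycles lying over subvarieties of $W'$ of dimension less than $t$; it is zero if $t=0$. The rank of $\mathcal S$ is at most $s+2=m-(t-1)+1$, so the induction hypothesis sends this kernel into $P$. We obtain homomorphisms
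$$\varphi_S:\CH_{q-t}(G(S))\longrightarrow\CH_q(F_j(X))/P,$$
compatible with the inclusions.

Since $\dim E_h=j+1+(q-t)$, it follows from (\ref{sch}) that $\varphi_{E_{h-1}}$, $\varphi_{E_{h-1}+E_h}$ and $\varphi_{E_h}$ have the same image. Now $\varphi_{E_k}=0$, because $E_k\subset\Pi_L$. Thus $\varphi_{E_0}=0$, and so $\varphi_{\mathcal E_L}=0$.

Finally, let $Z\subset G(\mathcal E)$ be a subvariety of dimension $q$. If $Z$ does not dominate $W$, its class is sent into $P$ by induction. If it does, its strict transform over $W'$ has the same push-forward to $F_j(X)$, and this lies in $P$ because $\varphi_{\mathcal E_L}=0$.
\end{proof}

We now turn to Chow groups with coefficients. Let $M$ be a cycle module over $K$ in the sense of Rost \cite{Ro}, for instance Milnor $K$-theory. For a scheme $Y$ of finite type over a finitely generated extension of $K$, we write $A_p(Y)=A_p(Y,M)$ for the homology of the complex whose term of degree $p$ is the sum of the $M(\kappa(y))$ over the points $y$ of dimension $p$. We use the following facts from \cite[Sections 3--5 and 8]{Ro}.
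\begin{itemize}
\item There are proper push-forwards and flat pull-backs, commuting in cartesian squares, and a long exact localization sequence.
\item The pull-back along an affine bundle of rank $c$ is an isomorphism from $A_p$ to $A_{p+c}$. In particular $A_p(\PP^N_K)=M(K)$ for $0\leq p\leq N$, and the complement of an $n$-plane has $A_p=0$ for $p\leq n$.
\item A morphism $Y\to T$ gives a spectral sequence
\begin{equation}\label{ss}
E^1_{a,b}=\bigoplus_{t\in T,\ \dim\overline{\{t\}}=a}A_b(Y_t)\ \Longrightarrow\ A_{a+b}(Y).
\end{equation}
\end{itemize}

\begin{lem}\label{sec}
Let $\pi:P\to Y$ be the projective bundle of a vector bundle of rank $2$, and let $\sigma,\sigma'$ be two sections. For $\beta\in A_m(Y)$, we have $\sigma_*\beta-\sigma'_*\beta\in\pi^*A_{m-1}(Y)$.
\end{lem}

\begin{proof}
The complement of $\sigma'(Y)$ is an affine bundle of rank one, so localization gives $\sigma_*\beta=\pi^*\gamma+\sigma'_*\beta'$ for some $\gamma$ and $\beta'$. The class $\pi^*\gamma$ is supported at generic points of fibres, so $\pi_*\pi^*\gamma=0$. Applying $\pi_*$, we get $\beta'=\beta$.
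\end{proof}

For a closed subset $Z\subset\PP^N$, let $\Fl(Z)$ be the scheme of pairs $(y,\ell)$, where $\ell\subset Z$ is a line and $y\in\ell$. Its fibre over $y\in Z$ is a closed subset $\Fl(Z)_y\subset\PP^{N-1}_{\kappa(y)}$.

\begin{lem}\label{flag}
Let $m\geq1$. Suppose that $A_p(\PP^N\setminus Z)=0$ for $p\leq m$, and that $A_b(\PP^{N-1}_{\kappa(y)}\setminus\Fl(Z)_y)=0$ whenever $y\in Z$ has dimension $a$ and $a+b\leq m$. Then $A_{m-1}(\Fl(Z))\to A_{m-1}(\Fl(\PP^N))$ is bijective.
\end{lem}

\begin{proof}
It is enough to show that $\Fl(\PP^N)\setminus\Fl(Z)$ has $A_p=0$ for $p\leq m$. By localization, we may treat separately the parts lying over $Z$ and over $U=\PP^N\setminus Z$. For the first part we use (\ref{ss}).

The complement of the diagonal in $U\times\PP^N$ is an affine bundle of rank one over the second part. So we must show that this complement has $A_{p+1}=0$. For any section $\sigma$ of the projection $\mathrm{pr}:U\times\PP^N\to U$, the map $\sigma_*$ is split by $\mathrm{pr}_*$. Hence the group $A_{p+1}$ of the complement of $\sigma(U)$ is isomorphic to the kernel of $\mathrm{pr}_*$ in degree $p+1$, and we may replace the diagonal by a constant section. The complement is then filtered by schemes $U\times\mathbb A^c$ with $c\geq1$, and $A_{p+1}(U\times\mathbb A^c)\simeq A_{p+1-c}(U)=0$.
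\end{proof}

\begin{prop}\label{van}
Let $n\geq0$, and suppose that $\sum d_l^{\,i+n}+2n\leq N$. Then $A_p(\PP^N\setminus X)=0$ for $p\leq n$.
\end{prop}

\begin{proof}
We argue by induction on $n$, for all fields, levels and systems of forms at once. By Lemma \ref{chain} (1), $X$ contains an $n$-plane $\Lambda$ defined over $K$. So $A_p(X)\to A_p(\PP^N)$ is surjective for $p\leq n$, which settles the case $n=0$. Let $n=m+1\geq1$. The vanishing for $p\leq m$ holds by induction. By localization, it remains to prove that $A_m(X)\to A_m(\PP^N)$ is injective, or equivalently that
$$A_m(\Lambda)\longrightarrow A_m(X)\quad\text{is surjective.}$$
We fix a point $o\in\Lambda(K)$.

\smallskip
\textbf{The case $m=0$.} Let $x\in X$ be a closed point, with residue field $L$. Since $A_0(\PP^1_L)=M(L)$, it suffices to join $x$ to $o$ in $X_L$ by a chain of morphisms from $\PP^1_L$, linked at $L$-points. If $i\geq1$, Lemmas \ref{num} (1) and \ref{chain} (2) give a chain of lines.

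If $i=0$, the field $K$ is algebraically closed. We may assume $x\neq o$. Using a projective transformation, choose a smooth complete intersection $g_1=\dots=g_r=0$ of degrees $d_l$ through $x$ and $o$. The geometric generic member of the family $f_l+\lambda g_l=0$ is a smooth Fano variety, hence is rationally chain connected \cite[V.2.13]{Ko}. A connected union of rational curves joining $x$ to $o$ in it specializes, at $\lambda=0$, to such a union in $X$.

\smallskip
\textbf{The case $m\geq1$.} Put $\tau=i+m$, so that $N\geq\sum d_l^{\tau+1}+2m+2$. Pulling back to the universal line and pushing forward to $X$ defines a map
$$c:A_{m-1}(\Fl(X))\longrightarrow A_m(X).$$

We first show that the image of $c$ comes from $\Lambda$. Let $y\in X$ have dimension $a\leq m$. By (\ref{exp}), the fibre $\Fl(X)_y\subset\PP^{N-1}_{\kappa(y)}$ is defined by forms of degrees $1,2,\dots,d_l$, for $l=1,\dots,r$. This system has $\tau$-weight at most $\sum d_l^{\tau+1}\leq N-1-2m$, and $\kappa(y)$ has level $\leq i+a$. The induction hypothesis applies to it, with $m-a$ in place of $n$. Thus Lemma \ref{flag} applies to $Z=X$. It also applies to $Z=\Lambda$. Therefore $A_{m-1}(\Fl(\Lambda))\to A_{m-1}(\Fl(X))$ is bijective, and the image of $c$ is contained in that of $A_m(\Lambda)$.

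We now show that $c$ is surjective. A class in $A_m(X)$ is the image of some $\alpha\in A_m(V)$, where $V\subset X$ is closed of dimension at most $m$. Choose a linear subspace $H\subset\PP^N$ of codimension $m+1$ which misses $V\cup\{o\}$. If $K$ is finite, such an $H$ exists over every finite extension of large degree; we then argue over two extensions of coprime degrees and push forward to $K$. Set
$$Y=\{(y,z)\in V\times H\ ;\ \text{the lines }\overline{yz}\text{ and }\overline{oz}\text{ lie in }X\}.$$
By (\ref{exp}), each fibre $Y_y$ is defined in $H_{\kappa(y)}$ by forms of degrees
$$1,1,2,2,\dots,d_l-1,d_l-1,d_l\qquad(l=1,\dots,r).$$
By Lemma \ref{num}, the $\tau$-weight of this system satisfies
$$\sum b_{0,\tau}(d_l)+2m\leq\sum d_l^{\tau+1}+m+1\leq N-m-1=\dim H.$$
The induction hypothesis for the fibres, together with (\ref{ss}), gives $A_m((V\times H)\setminus Y)=0$. Hence both maps
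$$A_m(Y)\longrightarrow A_m(V\times H)\longrightarrow A_m(V)$$
are surjective, and $\alpha$ lifts to a class $\beta\in A_m(Y)$.

Regard $y$, $z$ and $o$ as morphisms $Y\to X$. The lines $\overline{yz}$ form a $\PP^1$-bundle over $Y$ with two sections, pulled back from the universal line by a proper morphism $Y\to\Fl(X)$. The same holds for the lines $\overline{oz}$. By Lemma \ref{sec}, the classes $y_*\beta-z_*\beta$ and $z_*\beta-o_*\beta$ lie in the image of $c$. Finally $o_*\beta=0$, since $A_m(\operatorname{Spec}K)=0$ for $m\geq1$. So our class $y_*\beta$ lies in the image of $c$.
\end{proof}

\begin{thm}\label{th}
Let $K$ be a field of level $\leq i$. Let $X\subset\PP^N_K$ be defined by forms of degrees $d_1,\dots,d_r$, not all equal to $1$, and let $m\geq0$.
\begin{enumerate}
\item Suppose that $\sum d_l^{\,i+m+1}\leq N$, and that $m\geq2$ or $i\geq1$. Then $X$ contains an $m$-plane defined over $K$, and $\CH_m(X)$ is freely generated by its class. More generally, for $j+q\leq m$, the push-forward from $\CH_q(F_j(X))$ to the group $\CH_q$ of the Grassmannian of $j$-planes in $\PP^N$ is an isomorphism.
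\item Suppose that $\sum d_l^{\,i+m+1}+2(m+1)\leq N$. Then, for every cycle module $M$ over $K$, the map $A_p(X,M)\to A_p(\PP^N,M)$ is bijective for $p\leq m$ and surjective for $p=m+1$.
\end{enumerate}
\end{thm}

\begin{proof}
In (1), for $0\leq s\leq m$ we have $i+m-s\geq1$ or $s\geq2$. By Lemma \ref{num}, the inequalities of Proposition \ref{fano} hold for $m$, and hence for every smaller integer. Assertion (2) follows from Proposition \ref{van} with $n=m+1$, by localization.
\end{proof}

\begin{rem}
Proposition \ref{fano} is more precise than Theorem \ref{th} (1). For a hypersurface over an algebraically closed field and fixed $m\geq1$, the bound on $N$ that it requires is asymptotic to $2d^{m+1}/(m+1)$ as $d\to\infty$.
\end{rem}

\begin{cor}
Let $m\geq2$, and let $X\subset\PP^N_{\mathbb C}$ be a smooth complete intersection with $\sum d_l^{m+1}\leq N$. Every homologically trivial cycle of dimension at most $m$ on $X$ is rationally equivalent to zero. In particular, the Griffiths groups of $X$ vanish in these dimensions.
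\end{cor}

\begin{proof}
Such a cycle has degree zero, and Theorem \ref{th} (1) applies with $i=j=0$.
\end{proof}

We denote by $\CH_q(Y,\nu)$ Bloch's higher Chow group, defined by cycles of dimension $q+\nu$ on $Y\times\Delta^\nu$.

\begin{cor}
Under the hypothesis of Theorem \ref{th} (2), suppose that $K$ is perfect. Then $\CH_q(X,\nu)\to\CH_q(\PP^N,\nu)$ is an isomorphism for $q+\nu\leq m$.
\end{cor}

\begin{proof}
The scheme $U=\PP^N\setminus X$ is smooth. The terms of the second page of its coniveau spectral sequence for motivic cohomology are graded pieces of groups $A_p(U,M)$, where $M$ is a cycle module formed from the motivic cohomology of fields \cite{De}. A point $x$ of dimension $p$ contributes to $\CH_q(U,\nu)$ through $\CH^{p-q}(\kappa(x),\nu)$, which is zero for $p>q+\nu$. So Proposition \ref{van} gives $\CH_q(U,\nu)=0$ for $q+\nu\leq m+1$. We conclude by the localization sequence \cite{Bl}.
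\end{proof}

We end with the lower bound on the exponent.

\begin{prop}\label{ex}
Let $K$ be algebraically closed, let $m\geq1$ and let $p$ be a prime. There is a hypersurface $X\subset\PP^N_K$, with
$$d=(m+1)p-m,\qquad N=p^m+m>\Big(\frac d{m+1}\Big)^m,$$
which has degree $d$ and contains two $m$-planes that are not rationally equivalent in $X$.
\end{prop}

\begin{proof}
Take coordinates $x_0,\dots,x_m$ and $y_\alpha$, for $\alpha\in\{0,\dots,p-1\}^m$, and define $X$ by
$$\sum_\alpha x_0^{m(p-1)-|\alpha|}x_1^{\alpha_1}\cdots x_m^{\alpha_m}\,y_\alpha^p=0.$$
It contains the $m$-plane $\Lambda=\{y=0\}$, and an $m$-plane $\Lambda'\subset\{x=0\}$. Put $L=K(x_1,\dots,x_m)$. In the chart $x_0=1$, the generic fibre of the projection to $\mathbb A^m$ is the affine cone $C$ over the projective hypersurface $Y=\{\sum x^\alpha y_\alpha^p=0\}$ over $L$. The restriction $\CH_m(X)\to\CH_0(C)$ sends $[\Lambda]$ to the class of the vertex, and $[\Lambda']$ to zero.

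Every closed point of $Y$ has degree divisible by $p$. Otherwise $Y$ would have a point over an extension of $K((x_1))\cdots((x_m))$ of degree prime to $p$. The value group $\Gamma$ of this extension contains $\ZZ^m$ with index prime to $p$, so the monomials $x^\alpha$ have distinct values in $\Gamma/p\Gamma$. The nonzero terms $x^\alpha y_\alpha^p$ then have distinct valuations, and cannot sum to zero.

Since $Y$ is the boundary of $C$ in the projective cone, the degree defines a homomorphism $\CH_0(C)\to\ZZ/p$. It takes the value $1$ on the vertex, so $[\Lambda]\neq[\Lambda']$.
\end{proof}

\begin{rem}
For $m\geq2$ and large $p$, these hypersurfaces satisfy $m<\lfloor N/d\rfloor$. For singular hypersurfaces, the degree map on $\CH_m$ is therefore not always injective in the range where it is expected to be injective with rational coefficients.
\end{rem}

\end{document}
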